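# Kac's classification for algebraic supergroups in odd characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the simple Lie superalgebras that arise from smooth algebraic supergroups over an algebraically closed field of characteristic $p>2$. They are the algebras of Kac's list, eleven further algebras for $p=3$, and two further algebras for $p=5$. For $p>3$ we also classify all simple Lie superalgebras with reductive even part. No Cartan matrix or invariant form is assumed, and no computer is used.

## 1. Results

Throughout, $k$ is algebraically closed of characteristic $p>2$. Lie superalgebras are finite-dimensional and satisfy $[v,[v,v]]=0$ for odd $v$.

Call a simple Lie superalgebra $L$ **integrable** if $\operatorname{ad}L_{\bar0}$ lies in the Lie algebra of the reduced algebraic group $\operatorname{Aut}L$. This is automatic in characteristic $0$. In characteristic $p$ it says exactly that $L$ comes from a smooth supergroup (Corollary C).

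**Theorem A.** The integrable simple Lie superalgebras with nonzero odd part are the following.

1. The classical algebras:
   - $\mathfrak{sl}(m|n)$ for $p\nmid m-n$ and $\mathfrak{psl}(m|n)$ for $p\mid m-n$, where $m,n\ge1$ and $m+n\ge3$;
   - $\mathfrak{osp}(m|2n)$ for $m,n\geq 1$;
   - $\mathfrak{spe}(n)$ and $\mathfrak{psq}(n)$ for $n\ge3$;
   - $D(2,1;a)$ for $a\ne0,-1$;
   - $G(3)$ and $F(4)$ for $p>3$.
2. The algebras of vector fields in $n$ odd variables: $W(n)$ and $S(n)$ for $n\ge3$, $\tilde S(n)$ for even $n\ge4$, and $H(n)$ for $n\ge4$.
3. The thirteen algebras of Table 1.

**Table 1.** Names are those of [BGL] and always denote the simple subquotient.

| $p$ | $L$ | type of $L_{\bar0}$ | highest weight of $L_{\bar1}$ | even, odd dimension |
|---|---|---|---|---|
| 3 | $\mathfrak g(1,6)$ | $C_3$ | $\omega_3$ | 21, 14 |
| 3 | $\mathfrak g(2,6)$ | $A_5$ | $\omega_3$ | 34, 20 |
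| 3 | $\mathfrak g(3,6)$ | $C_4$ | $\omega_3$ | 36, 40 |
| 3 | $\mathfrak g(4,6)$ | $D_6$ | $\omega_6$ | 66, 32 |
| 3 | $\mathfrak g(6,6)$ | $B_6$ | $\omega_6$ | 78, 64 |
| 3 | $\mathfrak g(8,6)$ | $E_7$ | $\omega_7$ | 133, 56 |
| 3 | $\mathfrak g(3,3)$ | $B_3$ | $\omega_3$ (two copies) | 21, 16 |
| 3 | $\mathfrak g(2,3)$ | $A_2A_1$ | $(\omega_1+\omega_2;\omega_1)$ | 10, 14 |
| 3 | $\mathfrak g(4,3)$ | $C_3A_1$ | $(\omega_2;\omega_1)$ | 24, 26 |
| 3 | $\mathfrak g(8,3)$ | $F_4A_1$ | $(\omega_4;\omega_1)$ | 55, 50 |
| 3 | $\mathfrak{el}(5;3)$ | $B_4A_1$ | $(\omega_4;\omega_1)$ | 39, 32 |
| 5 | $\mathfrak{el}(5;5)$ | $B_5$ | $\omega_5$ | 55, 32 |
| 5 | $\mathfrak{brj}(2;5)$ | $C_2$ | $\omega_1+\omega_2$ | 10, 12 |

The second theorem assumes no group action on $L$. Call a Lie algebra **reductive** if it is a quotient $I/J$ of Ad-stable subspaces of the Lie algebra of a connected reductive group. This includes all direct sums of abelian algebras, classical simple algebras, $\mathfrak{gl}_n$, $\mathfrak{sl}_n$ and $\mathfrak{pgl}_n$.

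**Theorem B.** Let $L$ be simple, with $L_{\bar1}\ne0$ and $L_{\bar0}$ reductive. If $p>3$, or if $L_{\bar1}$ is an irreducible $L_{\bar0}$-module, then $L$ is integrable.

Thus for $p>5$ the simple Lie superalgebras with nonzero odd part and reductive even part are exactly those of Theorem A(1). For $p=5$ one adds $\mathfrak{el}(5;5)$ and $\mathfrak{brj}(2;5)$.

**Corollary C.** Let $\mathbb G$ be a smooth connected affine algebraic supergroup, with even subgroup $G$ and Lie superalgebra $\mathfrak G$.

1. Every simple quotient $I/J$ of $G$-stable ideals of $\mathfrak G$ with nonzero odd part is listed in Theorem A. Every listed algebra arises in this way.
2. Suppose $\mathbb G$ is almost simple in the strong sense of [BZ]: it is semisimple and noncommutative, and its proper normal subgroups are finite. Suppose $[\mathfrak G_{\bar1},\mathfrak G_{\bar1}]$ is not central in $\mathfrak G_{\bar0}$. Then $L\subseteq\mathfrak G/M\subseteq\operatorname{Der}L$ for an ideal $M$ whose even part is central in $\mathfrak G_{\bar 0}$. Here $L$ is $\mathfrak{osp}(1|2n)$, $\mathfrak{psl}(n|1)$ with $p\mid n-1$, $\mathfrak{spe}(n)$, $\mathfrak{psq}(n)$, or one of the nine algebras of Table 1 with simple even part.

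### Previous work

In characteristic $0$ the classification is due to Kac [K]; see also [SNR]. Supergroups for his algebras were constructed in [FG, G].

The algebras of Table 1 were found by Elduque [E1, E2], Cunha and Elduque [CE], and Bouarroudj, Grozman and Leites [BGL]. Elduque [E3] obtained $\mathfrak g(2,3)$ from the Tits construction while describing the superalgebras built from adjoint and trivial $\mathfrak{psl}_3$-modules.

The strongest earlier classification in characteristic $p$ is [BGL]. It covers algebras with an indecomposable Cartan matrix, under some technical hypotheses. Without a Cartan matrix, the results I know concern special even parts:

- orthogonal algebras acting on spin modules [E2];
- three-dimensional simple Lie algebras [M];
- the groups $SL_2$, $PSL_2$ and $GL_2$ [Z].

Bouarroudj and Zubkov [BZ] began the study of almost simple supergroups in odd characteristic. They gave examples and described the case where $[\mathfrak G_{\bar1},\mathfrak G_{\bar1}]$ is the centre of $\mathfrak G_{\bar 0}$.

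What is new here is the **completeness** of the lists, in all ranks. We do not classify non-integrable simple superalgebras, and we leave Theorem B open for $p=3$ with reducible odd part.

Bracketing extreme weight vectors and filtering by a maximal subalgebra are ideas of Kac and Weisfeiler; see [K]. Bounding a prolongation by induced modules, as in §4, is in the spirit of Merkulov and Schwachhöfer [MS].

## 2. Preliminaries

For a connected reductive group, fix a maximal torus $T$ with Lie algebra $\mathfrak t$, and a Borel subgroup $B\supset T$ whose roots are positive. Let $\Phi$ be the root system and put $\Phi_0=\Phi\cup\{0\}$. We use Bourbaki's numbering.

Write $\lambda^*=-w_0\lambda$, write $\Delta(\lambda)$ for the Weyl module, and write $\mu(h)\in k$ for the differential of a weight $\mu$ at $h\in\mathfrak t$. The highest root of a simple factor is $\theta$.

We use the following standard facts; see [J] unless another source is given.

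- **(F1)** A simple module is simple over the Lie algebra if and only if its highest weight is restricted. For $p=3$, the simple $G_2$-modules of highest weight $b\omega_2$ factor through the special isogeny, so the Lie algebra does not act faithfully on them.
- **(F2)** (Premet [P]) A simple module with restricted highest weight has the same set of weights as the Weyl module, except possibly for $G_2$ with $p=3$.
- **(F3)** $\operatorname{Ext}^i(\Delta(\lambda),\Delta(\mu)^*)=0$ for $i>0$. In particular, extensions between simple Weyl modules split. The following are simple Weyl modules: minuscule modules, $S^2k^n$ for $SL_n$, the 7-dimensional $G_2$-module, and $\Lambda^ik^n$ for $SO_n$ with $2i\neq n$. The middle exterior power is a sum of two simple Weyl modules.
- **(F4)** A self-dual simple module of highest weight $\lambda$ is symplectic if $\langle\lambda,2\rho^\vee\rangle$ is odd, and orthogonal otherwise [St, Lemma 79].

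For a simple group and a dominant weight $\lambda\neq0$, the **level** of $\lambda$ is $\langle\lambda,\theta^\vee\rangle$. For $\nu\in\mathbb Z\Phi$, let $d(\nu)$ be the sum of the coefficients in $\nu$ of the simple roots not orthogonal to $\lambda$. The **depth** of a weight $\mu$ is $d(\lambda-\mu)$. Put
$$D=d(\lambda+\lambda^*),\qquad m=d(\theta).$$
Thus $D$ is the largest depth, and $|d(\alpha)|\le m$ for every root $\alpha$. Weights of level one are fundamental.

**Table 2.** The self-dual weights of level one.

| type | $\lambda$ | $D$ | $m$ | symplectic when |
|---|---|---|---|---|
| $A_{2i-1}$ | $\omega_i$ | $i$ | 1 | $i$ odd |
| $B_n,D_n$ | $\omega_1$ | 2 | 1 | never |
| $B_n$ | $\omega_n$ | $n$ | 2 | $n\equiv1,2 \pmod 4$ |
| $C_n$ | $\omega_i$, $i<n$ | $2i$ | 2 | $i$ odd |
| $C_n$ | $\omega_n$ | $n$ | 1 | $n$ odd |
| $D_n$, $n$ even | half-spin | $n/2$ | 1 | $n\equiv2\pmod 4$ |
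| $E_7$ | $\omega_7$ | 3 | 1 | always |
| $F_4$ | $\omega_4$ | 4 | 2 | never |
| $G_2$ | $\omega_1$ | 4 | 3 | never |

**Lemma 1.** If modules $M,N$ are generated by a highest weight vector $x$ and a lowest weight vector $y$ respectively, then $x\otimes y$ generates $M\otimes N$. This holds for the group and for its Lie algebra.

*Proof.* The negative unipotent part produces $M\otimes y$ from $x\otimes y$. The positive part then produces $M\otimes N$. ∎

From now on $L=L_{\bar0}\oplus V$ is simple and $V\ne0$. By simplicity, $L_{\bar0}=[V,V]$ acts faithfully on $V$, and $V=[L_{\bar0},V]$. Multiplying the bracket $V\times V\to L_{\bar0}$ by a nonzero scalar does not change the isomorphism class of $L$.

**Lemma 2** (cf. [SNR]). If $V=V_1\oplus V_2$ with nonzero $L_{\bar0}$-submodules $V_i$, then $[V_i,V_i]=0$.

*Proof.* Put $I=[V_1,V_1]$. The Jacobi identity gives $[I,V_2]\subseteq V_1\cap V_2=0$. Hence $I+[I,V_1]$ is a proper ideal of $L$. ∎

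In the rest of §2 and in §§3 and 5, $L$ is integrable. We fix a smooth connected subgroup $G\subseteq\operatorname{Aut}L$ whose Lie algebra $\mathfrak g$ contains $L_{\bar0}$. Since $V$ generates $L$, the group $G$ is a closed subgroup of $GL(V)$.

Recall that $\mathfrak{psq}(n)=\mathfrak{pgl}_n\oplus\mathfrak{sl}_n$, with odd bracket $XY+YX$ modulo scalars.

**Lemma 3.** If $G$ is almost simple and $V$ is a quotient of $\Delta(\theta)$, then $L\cong\mathfrak{psq}(n)$ with $n\ge3$.

*Proof.* The group $G$ is adjoint. Let $x,y\in V$ have weights $\theta,-\theta$. By Lemma 1, $h=[x,y]\in\mathfrak t$ is nonzero and determines the bracket.

We have $[x,x]=0$, so $[h,x]=0$ and $\theta(h)=0$. For $\alpha\perp\theta$, the root subgroup of $\alpha$ fixes $x$ and $y$, so $\alpha(h)=0$.

Suppose only one simple root is not orthogonal to $\theta$. Its coefficient in $\theta$ is $1$ or $2$, so $h=0$, which is impossible. Hence $G=PGL_n$ with $n\geq 3$, and $h$ is unique up to a scalar.

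The bracket pulled back to $\Delta(\theta)=\mathfrak{sl}_n$ is therefore a multiple of that of $\mathfrak{psq}(n)$. The latter has zero radical, so $V=\mathfrak{sl}_n$. ∎

## 3. Irreducible odd part

Assume that $V$ is irreducible over $L_{\bar0}$. Then $G$ is reductive. A scalar in $G$ acts trivially on $[V,V]$ and so equals $\pm1$. Thus $G$ is semisimple.

Write $V=V_1\otimes\dots\otimes V_r$ according to the simple factors of $G$. The highest weight $\lambda=\sum\lambda_j$ is restricted by (F1), and each $\lambda_j\ne0$.

Let $x,y$ be highest and lowest weight vectors, and put $h=[x,y]$. By Lemma 1, $h$ generates the $G$-module $L_{\bar0}$, and **$L$ is determined by $G$, $V$ and the line $kh$**. To identify $L$, it therefore suffices to show that this line is forced and to name a known algebra with the same $G$ and $V$.

The weight $\lambda+w_0\lambda$ of $h$ lies in $\Phi_0$ and is fixed by $w_0$, so it is zero. Hence $V$ is self-dual and $h\in\mathfrak t$.

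If $2\lambda$ is a root, then $G=Sp(V)$. Since $S^2V\cong\mathfrak g$ is simple, $L\cong\mathfrak{osp}(1|2n)$. Assume from now on that $2\lambda\notin\Phi$.

**Lemma 4.**

(a) $\lambda(h)=0$, and $\alpha(h)=0$ for all roots $\alpha\perp\lambda$. Each simple factor has a simple root with $\alpha(h)\ne0$.

(b) If $\mu$ is a weight of $V$ and neither $\lambda+\mu$ nor $\lambda-\mu$ lies in $\Phi_0$, then $\mu(h)=0$.

(c) If $\alpha(h)=\alpha^*(h)$ for all simple roots $\alpha$, then $V$ is symplectic.

*Proof.* (a) The vanishing statements follow as in Lemma 3. A factor whose roots all vanish on $h$ fixes $h$. Being normal, it centralizes $L_{\bar0}$, contrary to Schur's lemma.

(b) For $v$ of weight $\mu$, the Jacobi identity gives $\mu(h)v=-[[x,v],y]-[[y,v],x]=0$.

(c) The hypothesis and (a) give $w_0h=-h$. A representative of $w_0$ sends $x\mapsto cy$ and $y\mapsto c'x$, so $cc'=-1$. The invariant form then satisfies $0\ne(x,y)=cc'(y,x)=-(y,x)$. ∎

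For $r\ge2$, part (b) has the following consequence.

> $(*)$ If $\lambda_j-\nu$ is a weight of $V_j$ and $\nu\notin\Phi_0\cup\{2\lambda_j\}$, then $\nu(h)=0$.

**Factors $G_2$ when $p=3$.** Suppose such a factor occurs. By (c) and (F4), $r\ge2$. Write $\lambda_j=a\omega_1+b\omega_2$, where $a\ne0$ by (F1).

If $b\ne0$, apply $(*)$ to the weights $s_1s_2\lambda_j$ and $s_2s_1\lambda_j$. Then $h$ vanishes on $(a+3b)\alpha_1+b\alpha_2$ and on $a\alpha_1+(a+b)\alpha_2$. The determinant is $a^2$ modulo $3$, which contradicts (a). If $\lambda_j=2\omega_1$, then $\nu=2\alpha_1$ contradicts (a). So $\lambda_j=\omega_1$.

By (F2) and (F3), every $V_j$ therefore has the same weights as in characteristic $0$. In particular, all depths $0,\dots,D$ occur.

If $\lambda_j$ has level at least $2$, choose a simple root $\alpha$ of that factor with $\alpha(h)\ne0$. Then:

> $(**)$ Both $\lambda_j-2\theta$ and $\lambda_j-\theta-\alpha$ are weights of $V_j$. Neither $2\theta$ nor $\theta+\alpha$ lies in $\Phi_0$, and they do not both vanish on $h$.

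### 3.1. One factor, level one

Let $\lambda=\omega_i$ and $c=\alpha_i(h)\ne0$. The line $kh$ is forced, and $V$ is symplectic by (c). Since $0=2\lambda(h)=Dc$, we have $p\mid D$.

A weight of depth $d$ takes the value $-dc$ on $h$. By (b), $p\mid d$ whenever $m<d<D-m$. Hence $D\le2m+2$. Table 2 leaves
$$(A_5,\omega_3),\quad(B_6,\omega_6),\quad(C_n,\omega_3),\quad(D_6,\omega_6),\quad(E_7,\omega_7)$$
with $p=3$, and $(B_5,\omega_5)$ with $p=5$.

For $C_n$ with $n\ge5$, the weight $\varepsilon_1+\varepsilon_4+\varepsilon_5$ violates (b). All the remaining cases are in Table 1.

### 3.2. One factor, level at least two

We claim that $2(\lambda-\theta)\in\Phi_0$. If not, $(**)$ and (b) give $2\lambda=\theta+\alpha+\delta$ with $\delta\in\Phi_0$, where $\alpha\ne\theta$ and $\delta\ne\theta$.

Pairing with $\theta^\vee$ shows that the level is $2$ and that $\langle\alpha,\theta^\vee\rangle=\langle\delta,\theta^\vee\rangle=1$. So $\eta=\lambda-\theta$ is orthogonal to $\theta$. Moreover $2\eta=\alpha-\beta$, where $\beta=\theta-\delta$ is a positive root not orthogonal to $\theta$.

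The only simple roots not orthogonal to $\theta$ are $\alpha$ and $\alpha^*$, so one of them occurs in $\beta$. Since $\lambda=\lambda^*$ is dominant,
$$2(\eta,\eta)=2(\lambda,\eta)=(\lambda,\alpha)-(\lambda,\beta)\le0.$$
Thus $\eta=0$, and the claim follows.

Only the long roots of $C_n$ ($n\ge1$) are divisible by $2$ in the weight lattice. This leaves three cases.

- **$\lambda=\theta$.** Lemma 3 applies.
- **$C_n$, $\lambda=3\varepsilon_1$.** Here $p\ne3$ because $\lambda$ is restricted. Then (a) gives $h=0$, which is impossible.
- **$C_n$, $\lambda=2\varepsilon_1+\varepsilon_2$.** By (a) and (b), $h$ vanishes on $2\varepsilon_1+\varepsilon_2$, on $-\varepsilon_1+2\varepsilon_2$, and on $\varepsilon_i$ for $i\ge3$. So $p=5$ and $kh$ is forced. For $n\ge3$, the weight $\varepsilon_2+2\varepsilon_3$ gives $h=0$. Thus $n=2$ and $L\cong\mathfrak{brj}(2;5)$.

### 3.3. Two factors

Suppose $\lambda_j$ has level at least $2$. By $(*)$ and $(**)$, $2\lambda_j$ equals $2\theta$ or $\theta+\alpha$. Comparing levels gives $\lambda_j=\theta$.

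In rank one, this is the natural $SO_3$-module. In higher rank, $(*)$ gives $(\theta+\beta)(h)=0$ for every simple root $\beta$, so $\theta(h)\ne0$. By (a), no simple root is then orthogonal to $\theta$. Hence the type is $A_2$ and $\alpha_1(h)=\alpha_2(h)=-\theta(h)$. This forces $p=3$.

Suppose $\lambda_j$ has level one. By $(*)$, $p\mid d$ whenever $m<d<D$. So either $D\le m+1$, or $(D,m,p)=(4,2,3)$. The case $(C_n,\omega_2)$ with $n\ge4$ is excluded by the weight $\varepsilon_3+\varepsilon_4$.

Consequently each $V_j$ is a natural orthogonal or symplectic module, or one of
$$(B_3,\omega_3),\ (G_2,\omega_1);\qquad\text{for }p=3:\ (B_4,\omega_4),\ (C_3,\omega_2),\ (F_4,\omega_4),\ (A_2,\theta).\tag{1}$$

By (c), $V$ is symplectic. So we may take $V_1$ orthogonal and $V_2=k^{2n}$ symplectic. Let $c_j\ne0$ be the value of $h$ on the simple roots not orthogonal to $\lambda_j$. The equation $\lambda(h)=0$ reads
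$$D_1c_1+D_2c_2=0,\qquad D_2\in\{1,2\}.$$
Thus $kh$ is forced and $p\nmid D_1$.

If $V_1$ is natural, then $L$ is orthosymplectic. Otherwise $D_1\ge3$. If also $n\ge2$, apply (b) to $\mu_1+\varepsilon_2$, where $\mu_1$ is a weight of $V_1$ of depth $1$, and then of depth $2$. This gives $c_1=0$, a contradiction. So $n=1$.

The six cases of (1) now give, in order:

- $F(4)$, with $p\ne3$ because $D_1=3$;
- $G(3)$ for $p>3$, and $\mathfrak g(2,3)$ for $p=3$;
- $\mathfrak{el}(5;3)$, $\mathfrak g(4,3)$, $\mathfrak g(8,3)$ and $\mathfrak g(2,3)$.

The algebra $\mathfrak g(2,3)$ occurs twice because $G_2\times SL_2$ acts on its octonionic model [E3, §3].

### 3.4. At least three factors

In each factor choose a simple root $\beta_j$ with $c_j=\beta_j(h)\ne0$. Since $p\ne2$, some sum $c_i+c_j$ with $i\neq j$ is nonzero, say $c_1+c_2$.

By (b), $2\lambda-\beta_1-\beta_2\in\Phi_0$. This forces $r=3$ and $V=k^2\otimes k^2\otimes k^{2n}$, with third factor $Sp_{2n}$.

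If $n\ge2$, the same test gives $c_1=c_2=-c_3$, so $L\cong\mathfrak{osp}(4|2n)$. If $n=1$, then $c_1+c_2+c_3=0$. Every such triple of nonzero scalars is realized by some $D(2,1;a)$.

## 4. Skew prolongations

Let $H\subseteq GL(E)$ be a connected reductive group acting irreducibly, with derived group $H'$ and Lie algebra $\mathfrak h$. Define
$$P_0=\mathfrak h,\qquad P_{i+1}=\{\varphi\in\operatorname{Hom}(E,P_i):\varphi(e)(e)=0\text{ for all }e\in E\}.$$

**Proposition 5.** If $P_1\ne0$, then up to automorphisms of $H'$ one of the following holds.

(a) $H'=SL(E)$ with $\dim E\ge2$, or $H'=SO(E)$ with $\dim E\ge3$.

(b) $E$ and $P_1$ are the following simple Weyl modules.

| $H'$, up to isogeny | $E$ | $P_1$ |
|---|---|---|
| $Sp_{2n}$, $n\ge2$ | $k^{2n}$ | $E^*$ |
| $SL_l\times SL_n$, $l\ge3$, $n\ge2$ | $k^l\otimes k^n$ | $E^*$ |
| $SL_n$, $n\ge3$ | $S^2k^n$ | $(\Lambda^2k^n)^*$ |
| $SL_n$, $n\ge5$ | $\Lambda^2k^n$ | $(S^2k^n)^*$ |
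| $Spin_7$, $p=3$ | spin | $E^*$ |

(c) $\dim P_1=1$. Either $H'$ is almost simple of rank at least $2$ and $E$ has highest weight $\theta$, or $p=3$ and $E$ is the 7-dimensional $G_2$-module.

In (b) and (c) we have $P_2=0$, except for $Spin_7$, where $\dim P_2\le1$ and $P_3=0$.

*Proof.* We may enlarge $H$ by the scalars. Let $x,x^-$ be highest and lowest weight vectors of $E$, and let $\lambda$ be the weight of $x$. Put
$$\Sigma=\{\varphi(x):\varphi\in P_1\}\subseteq\mathfrak h.$$
This space is nonzero because $Hx$ spans $E$. It is stable under the parabolic subgroup $Q$ stabilizing $kx$. Skew-symmetry gives
$$\Sigma x=0,\qquad\Sigma E\subseteq\mathfrak hx.\tag{2}$$

**Step 1: the possible highest weights.** Take a $B$-stable line in $\Sigma$. If its weight were zero, it would be fixed by $H$ and consist of scalars, contrary to (2). So it is spanned by a root vector $e_\beta$ with $\beta$ dominant.

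The relevant structure constants are $\pm2$ and $\pm3$. They show that $\beta$ is the highest root of its factor, except that it may be the highest short root for $G_2$ with $p=3$.

We have $e_\beta x^-\ne0$, since otherwise Lemma 1 shows that $e_\beta$ kills $E$. So (2) gives
$$\lambda+\lambda^*=\beta+\delta,\qquad\delta\in\Phi_0.$$
In the exceptional $G_2$ case, this forces $H'=G_2$ and $\lambda=\omega_1$. Otherwise $\beta=\theta$.

Suppose $\delta$ is zero or belongs to another factor. Then there are at most two factors, and each has $\lambda_j+\lambda_j^*$ equal to its highest root. So each is $SL$ or $Sp$ on its natural module.

In the remaining case $H'$ is almost simple, and $\langle\delta,\theta^\vee\rangle$ is even and nonnegative. If $\delta=\theta$, then $\lambda=\theta$ or $E=S^2k^n$. If $\delta\perp\theta$, then $\lambda$ has level one and $\lambda+\lambda^*-\theta$ is a root. Inspection of the level one weights leaves the natural orthogonal modules and
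$$\Lambda^2k^n\ (n\ge5),\quad(B_3,\omega_3),\quad(B_4,\omega_4),\quad(D_5,\omega_5),\quad(E_6,\omega_1),$$
$$(C_n,\omega_2)\ (n\ge3),\quad(F_4,\omega_4),\quad(G_2,\omega_1).$$

We now set aside case (a), which includes $SL_2\otimes SL_2=SO_4$.

For $Sp(E)$, taking the scalar part of $\varphi(e)$ embeds $P_1$ in $E^*$. Indeed, a trilinear form that is skew in its first two arguments and symmetric in its last two is zero.

When there are two factors, we first enlarge $H$ to $GL_l\otimes GL_n$.

**Step 2: computing $P_1$.** Evaluation at $x$ embeds $P_1$ in $\operatorname{ind}_Q^H(\Sigma\otimes k_{-\lambda})$. A simple $Q$-module of lowest weight $\gamma$ embeds in $\operatorname{ind}_B^Qk_\gamma$. Induction is left exact and transitive, so:

> $P_1$ has a filtration whose quotients embed in the modules $\Delta(\lambda-\gamma)^*$. Here $\gamma$ runs over the lowest weights of those $Q$-composition factors of $\Sigma$ for which $\lambda-\gamma$ is dominant.

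Let $\mathfrak l$ be the Levi subalgebra of $\operatorname{Lie}Q$. In every remaining case, each nonzero integer $\langle\lambda,\gamma^\vee\rangle$ is nonzero in $k$. (The adjoint $G_2$ case with $p=3$ is excluded by (F1).) By (2), $\Sigma$ therefore contains no negative root vector outside $\mathfrak l$.

*Positive roots $\gamma$ outside $\mathfrak l$.* These contribute as follows.

- If $\lambda$ is minuscule, there is no contribution.
- For $S^2k^n$, only $\gamma=\alpha_1$ contributes, giving $(\Lambda^2k^n)^*$.
- If $\lambda$ is the highest short root, only $\gamma=\lambda$ contributes, giving a trivial $H'$-module.
- If $\lambda=\theta$, then $e_\gamma x^-\ne0$, and (2) again forces $\gamma=\lambda$.

*The Levi part.* By (2), $\Sigma\cap\mathfrak l$ lies in the annihilator $\mathfrak a\subseteq\mathfrak l$ of $kx$ and $E/\mathfrak hx$. When $H'$ is almost simple, let $E_d$ be the part of $E$ of depth $d$. Then $\mathfrak a$ kills $E_0$ and every $E_d$ with $d>m$.

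- For $k^l\otimes k^n$, we have $E/\mathfrak hx=k^{l-1}\otimes k^{n-1}$. So $\mathfrak a$ is a line in the centre of $\mathfrak l$, contributing $E^*$.
- For $\Lambda^2k^n$, we have $E_2=\Lambda^2k^{n-2}$ and $\mathfrak a\subseteq\mathfrak{sl}_2$. Then $\gamma=-\alpha_1$ contributes $(S^2k^n)^*$.
- For $(B_3,\omega_3)$, the conditions on $E_0$ and $E_3$ give $\mathfrak a\subseteq\mathfrak{sl}_3$. The adjoint factor has $\lambda-\gamma=(\frac32,\frac12,-\frac12)$, which is not dominant. A trivial factor occurs only for $p=3$, and contributes $E^*$.
- For $(G_2,\omega_1)$, we have $\mathfrak a\subseteq\mathfrak{sl}_2$, and $\omega_1+\alpha_2$ is not dominant.

In all other cases $\mathfrak a=0$, as we now show. For $S^2k^n$, $D_5$ and $E_6$ we have $(D,m)=(2,1)$, and $E_2$ is $S^2k^{n-1}$, $k^5$ and $k^{10}$ respectively. For $B_4$, $C_n$, $F_4$ and $\lambda=\theta$ we have $(D,m)=(4,2)$ and $E_3\cong E_1^*$ over the derived Levi subgroup.

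In each of these cases, every coroot of $\mathfrak l$ acts nontrivially on $E_{m+1}$. So the ideal $\mathfrak a$ contains no root vector. It therefore lies in $\mathfrak t$ and is killed by $\lambda$ and by the roots of $\mathfrak l$. Since it kills $E_D$ and $p\nmid D$, it is zero. For the adjoint module of type $A$, use both $E_3$ and $E_4$.

These bounds give the values of $P_1$ in (b), and they give $P_1=0$ for $B_4$, $D_5$ and $E_6$.

For two factors, $P_1=E^*$ is the space supplied by the usual grading of $\mathfrak{sl}(l|n)$. Its values span a space containing $\mathfrak{sl}_l+\mathfrak{sl}_n$. So both factors of the original group are special linear.

If $\lambda$ is a root, then $\dim P_1=1$, and a generator of $P_1$ is an $H'$-embedding $E\to\mathfrak h$. The description of $B$-stable lines in Step 1 now gives (c).

**Step 3: higher prolongations.** Suppose $P_2\ne0$. The nonzero $B$-module $\{\psi(x):\psi\in P_2\}$ contains the highest weight vector $\varphi^+$ of $P_1$. Since $\psi(x)(e)=-\psi(e)(x)$, the element $z=\varphi^+(x^-)$ lies in $\Sigma$. It is nonzero by Lemma 1, it has weight $w_0\gamma$, and it also lies in $w_0\Sigma$.

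For $S^2k^n$, $\Lambda^2k^n$ and case (c), the weight of $z$ is $-\alpha_{n-1}$, $\alpha_{n-1}$ and $-\lambda$ respectively. Step 2 shows that none of these occurs in $\Sigma$.

For $k^l\otimes k^n$ with $l\ge3$, we have $z\in\mathfrak a\cap w_0\mathfrak a=0$.

For $Sp(E)$, the element $z$ kills $x$ and $x^-$, so its scalar part is zero. But the scalar part of $\varphi^+$ is the highest weight vector of $E^*$, which is nonzero on $x^-$.

Only $Spin_7$ remains. Here
$$S^2E=k\oplus\Lambda^3k^7,\qquad\Lambda^2E=\mathfrak{so}_7\oplus k^7,$$
and $\Sigma\subseteq\mathfrak{so}_7$. Under $P_1\cong E$, evaluation is therefore a multiple of the projection $E\otimes E\to\mathfrak{so}_7$.

An element of $P_2$ is thus an endomorphism $A$ of $E$ with $Ae\wedge e\in k^7$ for all $e$. Nonzero elements of $k^7\subset\Lambda^2E$ are Clifford multiplications and have rank at least $4$. Hence $Ae\wedge e=0$ and $A$ is scalar. So $\dim P_2\le1$, and a nonzero element of $P_2$ is injective on $E$. It follows that $P_3=0$. ∎

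## 5. Reducible odd part

Assume that $V$ is reducible over $L_{\bar0}$. We may assume that it is reducible over $G$. Indeed, if it is $G$-irreducible, then it equals its $L_{\bar0}$-socle. Lemma 2 then gives a grading of $L$, and we replace $G$ by the connected centralizer of the grading torus in $\operatorname{Aut}L$.

Let $U\ne0$ be a maximal proper $G$-submodule of $V$, and put $E=V/U$. Every nonzero ideal of $\hat L=\mathfrak g\oplus V$ contains $L$. Filter $\hat L$ by
$$F_{-1}=\hat L,\qquad F_0=\mathfrak g\oplus U,\qquad F_{i+1}=\{a\in F_i:[a,\hat L]\subseteq F_i\}\quad(i\ge0).$$
The filtration decreases strictly until it reaches zero. The quotient $\mathrm{gr}_i=F_i/F_{i+1}$ has the parity of $i$, and for $i\ge0$ it embeds in $\operatorname{Hom}(E,\mathrm{gr}_{i-1})$. Since $U\subseteq F_1$, we have $\mathrm{gr}_1\ne0$.

Let $H$ be the image of $G$ in $GL(E)$, and let $K$ be the scheme-theoretic kernel. The group $H$ is reductive. The group $K$ acts trivially on every $\mathrm{gr}_i$, so it is unipotent. Hence a maximal torus $T$ of $G$ maps isomorphically onto one of $H$.

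The $H$-stable space $\mathrm{gr}_0$ thus contains $\mathfrak t$, and so equals $\mathfrak h$. It follows that $K$ is smooth and $\mathrm{gr}_i\subseteq P_i$. Proposition 5 applies.

We use two observations.

- If $\mathrm{gr}_2=0$, then $K$ is étale, hence central, and $G$ is reductive. Since $K$ is unipotent, $G=H$.
- If $V$ splits over $L_{\bar0}$ as $E\oplus U$ with $U\cong\mathrm{gr}_1$, then Lemma 2 gives
$$L\cong E\oplus\mathrm{gr}_1(E)\oplus\mathrm{gr}_1.\tag{3}$$
Here $\mathrm{gr}_1(E)\subseteq\mathfrak{gl}(E)$ is the span of the values of $\mathrm{gr}_1$. So $L$ is determined by $\mathrm{gr}_1\subseteq P_1$.

### 5.1. Cases (b) and (c)

In case (b) with $\mathrm{gr}_2=0$, the module $V$ splits by (F3). By (3), $L$ is $\mathfrak{osp}(2|2n)$, $(\mathfrak p)\mathfrak{sl}(l|n)$, $\mathfrak{spe}(n)$ or $\mathfrak g(3,3)$, since these algebras have gradings with the given $E$.

Suppose $H'=Spin_7$ and $\mathrm{gr}_2\ne0$. Then $K$ is a one-dimensional $Spin_7$-stable subgroup of $\operatorname{Hom}(E,U)\cong\operatorname{End}E$. Nontrivial orbits of $Spin_7$ have dimension greater than one, so $K$ is the line of scalars. The resulting central extension of $Spin_7$ splits, because $H^2(Spin_7,k)=0$.

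By (F3), we can now write $V=E\otimes k^2$ and $\mathfrak g=\mathfrak{so}_7\oplus\mathfrak c$. Here $\mathfrak c$ acts on $k^2$ by upper triangular matrices. These have trace zero, because scalars of $\mathfrak h$ act on $E$ and $U$ with opposite signs.

For $v=e\otimes s$, invariance gives $[v,v]=q(e)c(s)$, where $q$ is the invariant quadratic form and $c:k^2\to\mathfrak c$ is quadratic. The identity $[[v,v],v]=0$ gives $c(s)s=0$. So $c(s)$ is strictly upper triangular, and hence zero for generic $s$. Thus $c=0$ and $L_{\bar0}=\mathfrak{so}_7$. Now $V$ splits, and again $L\cong\mathfrak g(3,3)$.

In case (c), $G=H$ and $\dim U=1$. If $V$ split, then $L_{\bar0}=[E,U]\cong E$ would kill $U$, contrary to $V=[L_{\bar0},V]$. So $V$ is a nonsplit extension, and $G$ is semisimple. The module $V$ is generated by its highest weight vector, so it is a quotient of a Weyl module. This excludes the 7-dimensional $G_2$ case, and Lemma 3 gives $L\cong\mathfrak{psq}(n)$.

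### 5.2. Realization by vector fields

Case (a) remains. Put $n=\dim E$. By the PBW theorem, the coinduced algebra
$$A=\operatorname{Hom}_{\mathcal U(F_0)}(\mathcal U(\hat L),k)$$
is a Grassmann algebra on generators $\xi_1,\dots,\xi_n$. Let $\mathfrak m$ be its maximal ideal.

This gives the usual $G$-equivariant embedding
$$\hat L\subseteq\operatorname{Der}A=W(n)=\bigoplus_{i=-1}^{n-1}W_i,$$
under which $F_i$ is induced by the standard filtration. Choose the $\xi_i$ to be $T$-eigenvectors. If $H$ contains the scalars, then $L$ is a graded subalgebra.

### 5.3. The case $H'=SL(E)$

Let $S_i\subseteq W_i$ be the divergence-free part, and let $R\subseteq W_1$ be spanned by the fields $\xi_i\sum_j\xi_j\partial_j$.

*The nonzero submodules of $W_1$ are among $R$, $S_1$ and $W_1$.* A submodule containing some $\xi_i\xi_j\partial_l$ with distinct indices contains $S_1$, and $W_1/S_1$ is simple. Any other submodule is spanned by weight vectors $\xi_i\sum_{j\ne i}c_j\xi_j\partial_j$. Applying $\xi_j\partial_l$ shows that $c_j=c_l$, so the submodule is $R$.

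Suppose $\mathrm{gr}_1=R$. Its elements have the form $\varphi(e)e'=\eta(e)e'-\eta(e')e$ with $\eta\in E^*$. If $\varphi(e)=0$ for some $e\ne0$, then $\varphi=0$. Hence $\mathrm{gr}_2=0$. By (F3) and (3), $L\cong(\mathfrak p)\mathfrak{sl}(n|1)$. This covers $n=2$, where $W_1=R$.

Now let $n\ge3$. For $b\in I$ and distinct $a,l\notin I$, we have
$$[\xi_a(\xi_b\partial_b-\xi_l\partial_l),\ \xi_I\partial_l]=2\xi_a\xi_I\partial_l,\qquad[\xi_a\xi_b\partial_b,\ \xi_I\xi_l\partial_l]=\xi_a\xi_I\xi_l\partial_l.$$
Together with the action of $\mathfrak{sl}_n$, these formulas show that $W_{-1}+S_1$ generates $S(n)$ and that $W_{-1}+W_1$ generates $W(n)$. So $\mathrm{gr}_1=W_1$ gives $L=W(n)$.

Finally suppose $\mathrm{gr}_1=S_1$. Then $\mathrm{gr}_i=S_i$ for all $i\ge1$, because a field whose derivatives are divergence-free has constant divergence. If $H=GL(E)$, then $L$ is graded and generated by its odd part, so $L=S(n)$.

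If $H=SL(E)$, then $\mathrm{gr}\,L=S(n)$. The subgroup scheme $\mu_n\subset T$ grades $L$ by degree modulo $n$. Hence $L$ is the sum of $S_0,\dots,S_{n-2}$ and the graph of an $\mathfrak{sl}_n$-map $W_{-1}\to W_{n-1}$. This graph is spanned by the fields $(1+c\,\xi_1\cdots\xi_n)\partial_i$ for some $c\in k$.

If $c=0$, then $L=S(n)$. Otherwise $n$ is even by parity, and rescaling the $\xi_i$ gives $L\cong\tilde S(n)$.

### 5.4. The case $H'=SO(E)$

For $\varphi\in P_1$, the identity $(\varphi(e)e,e)=0$ shows that the scalar part of $\varphi$ vanishes. Hence $P_i=\Lambda^{i+2}E^*$ for $i\ge1$. These are the Hamiltonian fields of degree $i$ for the form $\omega_0=\sum(d\xi_i)^2$, written in orthonormal coordinates.

We claim that $L$ consists of Hamiltonian fields in suitable coordinates. This is clear if $L$ is graded, so assume $H=SO(E)$.

Let $\Omega=A[d\xi_1,\dots,d\xi_n]$ be the de Rham complex, in which the $d\xi_i$ are even. It is exact in positive degrees in every characteristic. Indeed, it is a tensor product of complexes with $d(\xi(d\xi)^j)=(d\xi)^{j+1}$.

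The canonical map
$$\Omega^j\to\operatorname{Hom}_{\mathcal U(F_0)}(\mathcal U(\hat L),\Omega^j/\mathfrak m\Omega^j)$$
is a map of free $A$-modules that is bijective modulo $\mathfrak m$, so it is bijective. Thus $\hat L$-invariant forms correspond bijectively to their $F_0$-invariant values at the origin.

In particular, there is an even invariant 2-form $\omega$ whose value at the origin is $\omega_0$. The invariant form $d\omega$ has odd coefficients, so it vanishes at the origin. Hence $d\omega=0$.

The lowest term of $\omega-\omega_0$ is closed. So it equals $d(\sum f_i\,d\xi_i)$, with $f_i$ odd of degree at least $3$. The substitution $\xi_i\mapsto\xi_i-f_i/2$ removes this term. After finitely many steps $\omega=\omega_0$. Closed 1-forms are exact, so every field preserving $\omega_0$ is Hamiltonian. This proves the claim.

Since $L$ is perfect, it lies in the derived algebra $H(n)$, whose Hamiltonians have degrees $1,\dots,n-1$. As $\mathrm{gr}_1\ne0$, we get $n\ge4$.

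Linear and cubic Hamiltonians generate $H(n)$, because $\{\xi_a\xi_b\xi_c,\xi_c\xi_I\}=\pm\xi_a\xi_b\xi_I$ for distinct $a,b,c\notin I$. So $\mathrm{gr}_1=\Lambda^3E^*$ gives $L=H(n)$.

By (F3), the only other possibility is that $n=6$ and $\mathrm{gr}_1$ is one of the two summands of $\Lambda^3E^*$. The contractions of the simple module $\Lambda^4E^*$ span all of $\Lambda^3E^*$, so $\mathrm{gr}_2=0$. Then (F3) and (3) give $L\cong\mathfrak{spe}(4)$.

This proves that every integrable $L$ is listed in Theorem A.

## 6. Proof of Theorem B

Now assume only that $L_{\bar0}$ is reductive. Then a simply connected semisimple group $G$ acts on $L_{\bar0}$, and the action of $\mathfrak g=\operatorname{Lie}G$ comes from an equivariant homomorphism $\mathfrak g\to L_{\bar0}$ with central kernel. Its image $\mathfrak s$ satisfies $L_{\bar0}=\mathfrak s+\mathfrak t_0$, where $\mathfrak t_0=L_{\bar0}^T$ is abelian.

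To obtain $G$, keep the simple factors whose root spaces survive in $I/J$. If $p=3$ and only one root length of a factor $G_2$ survives, replace that factor by $SL_3$. Let $\mathfrak n,\mathfrak n^-\subset\mathfrak g$ be the positive and negative nilpotent subalgebras.

**Lemma 6.**

(a) Let $M$ be an irreducible $L_{\bar0}$-module that is restricted over $\mathfrak g$. Then $M$ is a simple $G$-module with restricted highest weight. The map $L_{\bar0}\to\mathfrak{gl}(M)$ is equivariant, and its image lies in $\operatorname{Lie}H$, where $H\subseteq GL(M)$ is generated by $G$ and the scalars.

(b) Let $M,N$ be $G$-modules generated over $\mathfrak g$ by a highest weight vector $x$ and a lowest weight vector $y$ respectively. Then every $\mathfrak g$-map $M\otimes N\to L_{\bar0}$ is a $G$-map.

*Proof.* (a) An eigenvector for $\mathfrak t_0+\mathfrak n$ presents $M$ as a quotient of a baby Verma module. That module is graded by the root lattice. It has a unique maximal $\mathfrak g$-submodule, which is graded and hence $\mathfrak t_0$-stable.

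So $M$ is simple over $\mathfrak g$, and it lifts to $G$ by Curtis's theorem [J, II.3.15]. Each element of $\mathfrak t_0$ acts on the weight spaces by an affine function of the weight, so it acts as an element of the Lie algebra of the maximal torus of $H$. Equivariance follows by applying root subgroups.

(b) The Lie algebra acts trivially on the $G$-module $\operatorname{Hom}_{\mathfrak g}(M\otimes N,L_{\bar0})$, so its weights have the form $p\nu$. Evaluation at $x\otimes y$ is injective by Lemma 1, so these weights lie in one translate of $\Phi_0$.

If $\nu\ne0$, choose a long root $\alpha$ not orthogonal to $\nu$. Then $p\nu-s_\alpha(p\nu)$ is a nonzero multiple of $p\alpha$. This is too long to be a difference of two elements of $\Phi_0$. So all weights are zero, and $G$ acts trivially. ∎

### Irreducible odd part

For $a\in\mathfrak g$, the derivation $(\operatorname{ad}a)^p-\operatorname{ad}a^{[p]}$ of $L$ vanishes on $L_{\bar0}$. It therefore acts on $V$ by a scalar $c$. Since $[V,V]\ne0$, we get $2c=0$. So $V$ is restricted, and $G$ acts on $L$ by automorphisms by Lemma 6.

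As in §3, $V$ is self-dual. Hence $\operatorname{Lie}H=\operatorname{Lie}\bar G\oplus k\cdot1$, where $\bar G$ is the image of $G$. Write $a\in L_{\bar0}$ as $a'+c$ accordingly. Then $a-a'$ is a derivation that vanishes on $L_{\bar0}$ and equals $c$ on $V$, so $c=0$. Thus $L$ is integrable.

### Reducible odd part, $p>3$

Let $U$ be a maximal proper $L_{\bar0}$-submodule, and put $E=V/U$. Filter $L$ as in §5, with $F_0=L_{\bar0}\oplus U$. The kernel of $L_{\bar0}\to\mathrm{gr}_0\subseteq\mathfrak{gl}(E)$ is a nilpotent ideal, so it is central. In particular, $\mathfrak g$ acts trivially on $\mathrm{gr}_2$.

**Step 1: $E$ is restricted.** Suppose its $p$-character $\chi$ is nonzero on a factor $\mathfrak g_j$. After conjugation, $\chi(\mathfrak n)=0$ [KW]. Let $e,f$ be root vectors for $\pm\theta$ in $\mathfrak g_j$. The $B$-conjugates of $f$ span $\mathfrak g_j$, so we may also assume $\chi(f)\ne0$.

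Choose an eigenvector $x\in E$ for $\mathfrak t_0+\mathfrak n$, and put $\Sigma=\mathrm{gr}_1(x)$.

We first show that $\mathfrak g_j$ does not centralize $\Sigma$. If it did, then by irreducibility it would centralize every value $\varphi(v)$ with $\varphi\in\mathrm{gr}_1$. Skew-symmetry would give $\varphi(av)=a\varphi(v)$ for $a\in\mathfrak g_j$, and hence $[\mathfrak g_j,\mathfrak g_j]\varphi(v)=0$. Then $\mathfrak g_j$ would kill a nonzero vector, although $f$ is invertible on $E$.

So $\Sigma$ meets the image of $\mathfrak g_j$ in a nonzero space stable under its Borel subalgebra. It contains no nonzero scalar, so it contains $e$. Therefore
$$eE\subseteq\mathrm{gr}_0\,x,\qquad e^2E\subseteq[e,\mathrm{gr}_0]x\subseteq kx.$$

Consider $E$ as a module for $\mathfrak{sl}_2=\langle e,f\rangle$. Each composition factor is a baby Verma module of dimension $p$, on which $e$ has at most two Jordan blocks. So $e^2$ has rank at least $p-4$ on each factor. Hence $p=5$ and $E$ is $\mathfrak{sl}_2$-irreducible.

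By Schur's lemma, the centralizer of this $\mathfrak{sl}_2$ in $\mathrm{gr}_0$ consists of scalars. This forces $G=SL_2$. But then $\dim\mathrm{gr}_0\,x\le2<3\le\operatorname{rank}e$, a contradiction.

**Step 2: the possibilities for $U$.** By Lemma 6(a), Proposition 5 applies to $E$. In its cases (b) and (c), $\mathrm{gr}_1=P_1$ by (F1).

In case (a), the submodules of $P_1$ found in §§5.3–5.4 are also all of its $\mathfrak g$-submodules. For $W_1$, this holds because distinct weights stay distinct modulo $p$. For $\Lambda^3E^*$, it follows from (F1).

Since $\mathrm{gr}_2$ is a trivial module, the generation statements of those sections leave only:

- $SL(E)$ with $\mathrm{gr}_1=R$, or $SL_3$ with $\mathrm{gr}_1=S_1$;
- $SO_3$, $SO_4$, or $SO_6$ with one summand of $\Lambda^3E^*$.

In all cases $U\cong\mathrm{gr}_1$ is a simple $G$-module. Also $\mathrm{gr}_2=0$, except possibly for $SO_4$.

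**Step 3: $V$ is a $G$-module.** The weights of the $G$-module $\operatorname{Ext}^1_{\mathfrak g}(E,U)$ are divisible by $p$. A cocycle is determined by its values on the simple root vectors and their negatives. So each weight has the form $\mu-\mu'\pm\alpha$, where $\mu$ is a weight of $U$, $\mu'$ is a weight of $E$, and $\alpha$ is simple.

In our cases, the levels of $E$ and $U$ sum to at most $3$, and to at most $2$ for a factor $A_1$. Thus every such weight pairs with each $\theta^\vee$ to at most $4<p$. The only dominant weight is therefore $0$, and $G$ acts trivially.

Let $G_1$ be the Frobenius kernel, and put $C=\operatorname{Hom}_{\mathfrak g}(E,U)$, a trivial $G$-module. There are exact sequences [J, I.9.19 and I.6.6]
$$0\to\operatorname{Ext}^1_{G_1}(E,U)\to\operatorname{Ext}^1_{\mathfrak g}(E,U)\to\operatorname{Hom}(\mathfrak g^{(1)},C),$$
$$\operatorname{Ext}^1_G(E,U)\to\operatorname{Ext}^1_{G_1}(E,U)^G\to H^2(G/G_1,C)=0.$$
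The last term of the first sequence has no nonzero $G$-invariants. So the $\mathfrak g$-module $V$ lifts to a $G$-module.

**Step 4: integrability.** If $V$ splits over $L_{\bar0}$, then (3) holds. The group $H$ acts on the right side of (3), so $L$ is integrable.

The $\mathfrak g$-modules $E$ and $U$ are isomorphic only for $Sp(E)$, including $SL_2$, and for $SO_4$. For $Sp(E)$, the algebra $\mathrm{gr}_0$ contains the scalars. A lift of $1$ is central in $L_{\bar0}$, and its eigenspaces split $V$. For $SO_4$, we have $V=E\otimes k^2$, and the bracket is $G$-invariant by Lemma 6(b). The argument with $c(s)s=0$ in §5.1 gives $L_{\bar0}=\mathfrak{so}_4$, so $V$ splits.

If $E\not\cong U$, then any $\mathfrak g$-complement to $U$ is $L_{\bar0}$-stable. By (F3), a complement exists unless $V$ is a quotient of $\Delta(\theta)$ that is nonsplit over $\mathfrak g$.

In that last case, $V$ is generated over $\mathfrak g$ by either extreme weight vector, and $\operatorname{End}_{\mathfrak g}V=k$. Each element of $\mathfrak t_0$ induces on $\mathfrak s$ the same derivation as some element of the Lie algebra of the adjoint torus. Hence $L_{\bar0}\subseteq\operatorname{Lie}\bar G+k\cdot1$. The bracket is $G$-invariant by Lemma 6(b), and the scalar parts vanish as in the irreducible case. ∎

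## 7. Existence, and proof of Corollary C

**The listed algebras are simple and integrable.** Simplicity of the classical algebras is standard. For Table 1, simplicity and the stated even and odd parts are established in [E1, E2, E4, CE, BGL].

The matrix algebras are integrable through the evident actions of classical groups. The algebras $D(2,1;a)$, $G(3)$, $F(4)$ and those of Table 1 have irreducible odd part, with the exception of $\mathfrak g(3,3)$. So Theorem B applies to them. For $\mathfrak g(3,3)$, apply Lemma 6(b) to its two spin summands.

For the algebras of vector fields, let $I$ be a nonzero ideal. By transitivity, $\mathrm{gr}\,I$ contains $W_{-1}$. It then contains the components of degrees $0$ and $1$, and hence everything by §§5.3–5.4. So these algebras are simple.

Their even parts are generated by the degree zero part, which integrates to $GL_n$, $SL_n$ or $SO_n$, together with even fields $X$ satisfying $X^2=0$. For $X$ one can take the monomial fields of degree at least $2$ in the algebra, or, for $H(n)$, the fields with monomial Hamiltonians of degree at least $4$.

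For such $X$, the maps $1+tX$ form a one-parameter group of automorphisms of $A$. Conjugation by $1+tX$ equals
$$1+t\operatorname{ad}X+\tfrac12t^2(\operatorname{ad}X)^2,$$
so it preserves $L$. This completes the proof of Theorem A. ∎

**Proof of Corollary C(1).** The smooth group $G$ acts on $I/J$, and its Lie algebra induces all even inner derivations. So $I/J$ is integrable.

Conversely, let $L$ be integrable. Then $((\operatorname{Aut}L)^\circ,L_{\bar1})$ is a Harish-Chandra pair. It defines a smooth connected supergroup (see [BZ, §1]) whose Lie superalgebra contains $L$ as an ideal. ∎

**Proof of Corollary C(2).** By [BZ, §2], $G$ is almost simple and $\mathfrak G_{\bar1}$ has no nonzero trivial quotient. Every noncentral $G$-submodule of $\mathfrak G_{\bar0}$ contains the perfect ideal $\mathfrak s$ generated by the short root vectors.

Factor out the largest $G$-stable ideal $M$ whose even part is central in $\mathfrak G_{\bar0}$, and let $V$ be the odd part of the quotient. Every nonzero $G$-stable ideal now contains the image of $\mathfrak s$. So there is a smallest one, $I$. It is perfect and has zero centralizer. Also $I_{\bar1}\ne0$, since otherwise $\mathfrak s$ would centralize $V$, and hence $[V,V]\supseteq\mathfrak s$.

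We show that $I$ is simple. It has finitely many maximal ideals, so each is $G$-stable. Let $N$ be one of them. The stable term of the lower central series of $N$ is invariant under $G$ and all derivations of $I$, so it is zero. Thus $N$ is nilpotent, and $N_{\bar0}$ is central in the even part.

Suppose $N\ne0$. Then $V'=\{v\in V:[v,N]\subseteq N\}$ is a proper submodule. Each $v\notin V'$ induces an odd surjective $I$-module map $N\to I/N$. Since $N_{\bar0}$ is central, the simple algebra $I/N$ must be purely even.

As $V$ has no trivial quotient, we can choose $v,w$ independent modulo $V'$. By Schur's lemma, the induced map $N\to(I/N)^2$ is onto. Choose $n,n'\in N_{\bar1}$ mapping to $(a,0)$ and $(0,b)$, where $[a,b]\ne0$. Then
$$[v,[w,[n,n']]]\equiv\pm[a,b]\pmod N.$$
But $\operatorname{ad}v\operatorname{ad}w$ induces an $I$-module map $[N,N]\to I/N$, and $[n,n']$ is central in $I_{\bar0}$. So its image is central in $I/N$, hence zero. This is a contradiction.

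Thus $L=I$ is simple and $L\subseteq\mathfrak G/M\subseteq\operatorname{Der}L$. Its even part is a subquotient of the Lie algebra of an almost simple group. Inspection of Theorem A gives the stated list. ∎
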